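\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}

\title{Scalar extension and definability in Milnor K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{19D45, 12L12, 12J10, 11G50}
\keywords{Milnor K-theory, anabelian geometry, unlikely intersections, interpretability}

\newcommand{\KM}{\operatorname{K}^{\mathrm{M}}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Nbb}{\mathbb{N}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Fbb}{\mathbb{F}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
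\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Ucal}{\mathcal{U}}
\renewcommand{\bar}{\overline}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{maintheorem*}{Main Theorem}

\begin{document}

\begin{abstract}
  We show that a field of Kronecker dimension at least two is determined, up to purely inseparable extensions, by its Milnor K-theory with coefficients in any commutative ring of characteristic zero.
  With rational coefficients, we show that the field can be recovered by first-order formulas which are the same for all such fields.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Milnor K-ring $\KM_{*}(K)$ of a field $K$ is generated by the group $K^{\times}$, placed in degree one, subject to the Steinberg relations $\{x,1-x\} = 0$.
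These relations are the only place where addition enters, and one would like to know whether they suffice to get it back.

Bogomolov-Tschinkel~\cite{BT09} and Cadoret-Pirutka~\cite{CP} showed that they do for function fields of transcendence degree at least $2$ over algebraically closed or finite fields.
Over algebraically closed fields, the recent preprints~\cite{OA1,OA2,OA3} reconstruct such function fields from Milnor K-theory modulo a prime and from pro-$\ell$ abelian-by-central Galois groups.
The work closest to ours is that of Topaz~\cite{Topaz}, which makes no finiteness assumption.
He proves that $\Qbb \otimes \KM_{*}(K)$ determines the perfect closure $K^{i}$ whenever $K$ has absolute transcendence degree at least $5$.

This paper strengthens Topaz's theorem in two directions.
We replace $\Qbb$ by \emph{arbitrary coefficients} of characteristic zero, such as $\Cbb$ or $\Qbb_{\ell}$, and we make the reconstruction over $\Qbb$ \emph{first-order}.
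Recall that the Kronecker dimension $\dim K$ is the absolute transcendence degree of $K$, increased by one in characteristic zero.

\begin{maintheorem*}
  Let $K$ be a field with $\dim K \geq 2$.
  \begin{enumerate}
    \item For every commutative ring $\Lambda$ of characteristic zero, the $\Lambda$-algebra $\Lambda \otimes \KM_{*}(K)$ determines $K^{i}$ up to isomorphism.
    \item The field $K^{i}$ is interpretable, by formulas independent of $K$, in the abelian group $\Qbb \otimes K^{\times}$ equipped with the binary relation $\{x,y\} = 0$.
          The first-order theory of this structure determines that of $K^{i}$.
          If $K$ is finitely generated of characteristic zero, then one sentence of this theory characterizes $K$ among all fields.
  \end{enumerate}
\end{maintheorem*}

The precise statements are in \S\ref{section:main}.
In particular, when $\Lambda$ is a field, Theorem~\ref{theorem:field_coefficients} describes all graded isomorphisms: in degree one, each is a scalar multiple of a map induced by an isomorphism of perfect closures.

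Neither hypothesis in (1) can be weakened.
If $\Lambda$ has positive characteristic, then $\Lambda \otimes \KM_{*}(K) = \Lambda$ for every algebraically closed $K$.
If $\dim K \le 1$, then $\KM_{2}(K)$ is torsion and $\Qbb \otimes \KM_{*}(K)$ depends only on $\dim K$.
We prove (2) only for rational coefficients, and we do not know whether it holds over every coefficient field.

Extending scalars changes the problem in two ways.
First, an element of $\Cbb \otimes K^{\times}$ is usually not a multiple of the class of a function, so the subspace $\Qbb \otimes K^{\times}$ must itself be recovered.
Second, the detection of valuations on which Topaz's argument rests, \cite[Theorem 3.1]{Topaz}, is false over $\Cbb$.
Indeed, embed $K = \Qbb(s,t)$ in $\Cbb$.
The two logarithmic partial derivatives $f,g : K^{\times} \to \Cbb$ satisfy $f(x) g(1-x) = f(1-x) g(x)$, yet no nonzero combination of them vanishes on the units of a valuation.

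Our proof has two main steps, both Diophantine.
Theorem~\ref{theorem:ground_fields} recovers the relatively algebraically closed subfields of dimension one, using Maurin's theorem on unlikely intersections~\cite{Maurin}.
Theorem~\ref{theorem:steinberg} then uses heights over such a subfield to recognize the pairs $(x,1-x)$ up to a scalar.
The configuration behind both steps is the one used in~\cite{BT09,CP} to parametrize lines, which exhibits $x-a$ as a multiple of both $1 - x/a$ and $1 - (1-x)/(1-a)$.
We do not use the theorem of Evans-Hrushovski~\cite{EH} and Gismatullin~\cite{Gismatullin}, which is the source of the bound $5$ in~\cite{Topaz}.

\section{Notation and preliminaries}

Unless otherwise stated, $\Lambda$ is a field of characteristic zero, and linear algebra is done over $\Lambda$.
We write $p$ for the characteristic exponent of $K$.

\subsection{Symbols}

Put $\Kcal_{*}(K) := \Lambda \otimes_{\Zbb} \KM_{*}(K)$ and $\Kcal_{K} := \Kcal_{1}(K)$.
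We use additive notation in $\Kcal_{K}$, and write $[x]$ for the class of $x \in K^{\times}$.
Thus $[x] = 0$ exactly when $x$ is a root of unity.

The product $\{X,Y\}$ on $\Kcal_{K}$ is alternating.
We write $X \perp Y$ if $\{X,Y\} = 0$, and we put $\Ann(X) := \{Y \in \Kcal_{K} \mid X \perp Y\}$.
A subspace is \emph{isotropic} if the product vanishes on it.
The kernel $\Scal_{K}$ of $\wedge^{2} \Kcal_{K} \to \Kcal_{2}(K)$ is spanned by the elements $[x] \wedge [1-x]$.

A linear isomorphism $\phi : \Kcal_{K} \to \Kcal_{L}$ is \emph{compatible} if it and its inverse preserve $\perp$.
Such a map carries $\Scal_{K}$ onto $\Scal_{L}$.
The compatible isomorphisms are therefore the degree-one parts of the graded isomorphisms $\Kcal_{*}(K) \cong \Kcal_{*}(L)$.

\begin{lemma}\label{lemma:retraction}
  If $E|F$ is a finitely generated extension, then $\Kcal_{*}(F) \to \Kcal_{*}(E)$ has a graded $\Kcal_{*}(F)$-linear retraction.
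  In particular, this map is injective for every extension $E|F$.
\end{lemma}
\begin{proof}
  For a finite extension, divide the norm map by the degree and use the projection formula.
  For $E = F(t)$, use the specialization homomorphism at $t = 0$.
  See~\cite[Chapter 7]{GS} for both maps.
  The first assertion follows by composition, and the second by passing to the limit.
\end{proof}

We treat these maps as inclusions, so that $\perp$ does not depend on the ambient field.
Note that $\Kcal_{*}(K) = \Kcal_{*}(K^{i})$.

\subsection{Rational elements}

The elements of $\Qcal_{K} := \Qbb \otimes K^{\times} \subset \Kcal_{K}$ are called \emph{rational}.
A subspace of $\Kcal_{K}$ is \emph{rational} if it is spanned by rational elements.
Expanding in a $\Qbb$-basis of $\Lambda$ shows that any intersection of rational subspaces is rational.
For instance, $\Kcal_{K} \cap \Kcal_{\bar F} = \Kcal_{F}$ if $F$ is relatively algebraically closed in $K$.

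The \emph{hull} of $X,Y \in \Kcal_{K}$ is the smallest $\Qbb$-subspace of $\Qcal_{K}$ whose $\Lambda$-span contains $X$ and $Y$.
It is finite dimensional.
By minimality, a $\Qbb$-linear map on the hull is zero as soon as its $\Lambda$-linear extension kills $X$ and $Y$.

\begin{lemma}\label{lemma:common_scalar}
  Let $R$ and $R'$ be $\Qbb$-vector spaces, and suppose that $\Lambda \otimes R'$ is a subspace of $\Lambda \otimes R$.
  Assume that every element of $R'$ outside some proper subspace $R''$ is a scalar multiple of an element of $R$.
  Then $R' \subset \lambda R$ for some $\lambda \in \Lambda^{\times}$.
\end{lemma}
\begin{proof}
  For $u \in R' \smallsetminus R''$, write $u = \lambda_{u} r_{u}$ with $r_{u} \in R$.
  The class of $\lambda_{u}$ modulo $\Qbb^{\times}$ depends only on $\Qbb u$.
  If $u,u' \in R' \smallsetminus R''$ are independent, choose $q \in \Qbb^{\times}$ with $u + qu' \notin R''$.
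  Then $r_{u+qu'}$ is a rational combination of $r_{u}$ and $r_{u'}$, and comparing coefficients gives $\lambda_{u}/\lambda_{u'} \in \Qbb^{\times}$.
  Since $R' \smallsetminus R''$ spans $R'$, the lemma follows.
\end{proof}

\begin{lemma}\label{lemma:pair_determines}
  Let $x \in \bar K$ be transcendental over the prime field.
  \begin{enumerate}
    \item If $[y] = [x]$ and $[1-y] = [1-x]$, then $y = x$.
    \item If $K$ is perfect and $[x],[1-x] \in \Kcal_{K}$, then $x \in K$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  In (1), we have $y = \zeta x$ and $1 - \zeta x = \zeta'(1-x)$ for roots of unity $\zeta,\zeta'$.
  Comparing coefficients gives $\zeta = \zeta' = 1$.
  For (2), apply (1) to the conjugates of $x$ over $K$.
\end{proof}

\subsection{Ground fields}

A \emph{ground field} of $K$ is a relatively algebraically closed subfield $k$ with $\dim k = 1$.
In characteristic zero, there is exactly one.
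In positive characteristic, each transcendental element lies in exactly one.
A ground field is a directed union of global fields, so the following applies to it.

\begin{fact}[Garland~\cite{Garland}, Bass-Tate~\cite{BassTate}]\label{fact:torsion}
  The group $\KM_{2}$ of a global field is torsion.
  Hence $\Kcal_{2}(k) = 0$ whenever $\dim k = 1$.
\end{fact}

\begin{lemma}\label{lemma:independent_powers}
  Suppose that $\dim k = 1$ and that $c \in k^{\times}$ is not a root of unity.
  Then $[c^{n}]$ and $[1-c^{n}]$ are linearly independent for all large $n$.
\end{lemma}
\begin{proof}
  A global field containing $c$ has absolute values with $|c|_{1} < 1 < |c|_{2}$.
  Suppose that $[1-c^{n}] = q_{n} [c]$, with $q_{n} \in \Qbb$, for infinitely many $n > 0$.
  The first absolute value gives $q_{n} \to 0$, while the second gives $q_{n} \to \infty$.
\end{proof}

\subsection{Heights}\label{subsection:heights}

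Suppose that $\dim k = 1$, and let $h$ be the absolute logarithmic Weil height on $\Pbb^{1}(\bar k)$ relative to some global subfield of $k$.
It induces a norm $\|\cdot\|$ on $\Qcal_{\bar k}$.
Let $\Gamma$ be a smooth projective curve over $\bar k$.
A set of points of $\Gamma$ is \emph{bounded} if $h \circ t$ is bounded on it for some nonconstant $t \in \bar k(\Gamma)$.
We need two standard facts, for which see~\cite[Chapters 4 and 5]{Lang}.
\begin{enumerate}
  \item On a bounded set, $h \circ t$ is bounded for \emph{every} $t \in \bar k(\Gamma)$.
  \item If $\Gamma$ has positive genus and $Q_{0} \in \Gamma$, then the points $Q$ for which $Q - Q_{0}$ is torsion in the Jacobian form a bounded set.
        This holds because the N\'eron-Tate height vanishes on torsion points.
\end{enumerate}

\begin{lemma}\label{lemma:torsion_translates}
  Let $\Gamma_{0} \subset \Gm^{m}$ be an irreducible closed curve over $\bar k$ which is not stable under any nontrivial translation.
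  Let $\Gamma$ be its smooth projective model, $f_{1},\ldots,f_{m}$ the coordinate functions, and $\Sigma \subset \Gamma$ the set of their zeros and poles.
  Then the points $Q \notin \Sigma$ for which there is another point $Q' \notin \Sigma$ with $[f_{i}(Q')] = [f_{i}(Q)]$ for all $i$ form a bounded set.
\end{lemma}
\begin{proof}
  Put $f = (f_{1},\ldots,f_{m})$, so that $f(Q') = \zeta f(Q)$ for a torsion point $\zeta$.
  As $f$ is birational onto $\Gamma_{0}$, the case $\zeta = 1$ accounts for finitely many $Q$.

  Let $G_{1},\ldots,G_{s}$ generate the ideal of $\Gamma_{0}$.
  If $\zeta \neq 1$, then some $G_{j}(\zeta f)$ is a nonzero function on $\Gamma$, and it vanishes at $Q$.
  Choose a function $t$ whose set of poles is $\Sigma$, so that $\Ocal(\Gamma \smallsetminus \Sigma)$ is finite and free over $\bar k[t]$.
  With $z = (z_{1},\ldots,z_{m})$ a tuple of variables, let $N_{j}(t,z) \in \bar k[t,z^{\pm 1}]$ be the norm of $G_{j}(zf)$.
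  Then $t(Q)$ is a root of the nonzero polynomial $N_{j}(t,\zeta)$.
  Its degree and the heights of its coefficients are bounded independently of $\zeta$, and hence so is $h(t(Q))$.
\end{proof}

\section{The local theory}

\subsection{Residues}

All our valuations are nontrivial and take values in $\Qbb$.
A valuation $v$ of $K$, with residue field $Kv$, extends to a linear form on $\Kcal_{K}$.
Reduction of units gives a linear map $\ker v \to \Kcal_{Kv}$, whose kernel is the subspace $\Ucal_{v}^{1}$ spanned by the principal units.
We extend it to a linear map
\[ \tau_{v} : \Kcal_{K} \to \Kcal_{Kv} \]
by choosing $\pi \in K^{\times}$ with $v(\pi) \neq 0$ and setting $\tau_{v}[\pi] = 0$.
For a point $Q$ of a curve, we write $\tau_{Q}$ for the map attached to $\ord_{Q}$.
Finally, define
\[ \iota_{v} : \wedge^{2} \Kcal_{K} \to \Kcal_{K}, \qquad \iota_{v}(X \wedge Y) = v(X) Y - v(Y) X. \]

\begin{lemma}\label{lemma:contraction}
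  One has $\iota_{v}(\Scal_{K}) = \Ucal_{v}^{1}$.
\end{lemma}
\begin{proof}
  The image of $[x] \wedge [1-x]$ is $v(x)[1-x]$ if $v(x) > 0$, it is $-v(1-x)[x]$ if $v(1-x) > 0$, and it is $v(x)[1-x^{-1}]$ if $v(x) < 0$.
  In the remaining case it is zero.
\end{proof}

Thus $\tau_{v} \circ \iota_{v}$ factors through $\Kcal_{2}(K)$, where it is the usual tame symbol.
In particular,
\begin{equation}\label{equation:tame}
  X \perp Y \quad \Longrightarrow \quad v(X) \tau_{v}(Y) = v(Y) \tau_{v}(X).
\end{equation}

\begin{lemma}\label{lemma:constants}
  Let $F$ be relatively algebraically closed in $K$, and let $A_{1},\ldots,A_{n} \in \Kcal_{F}$ be linearly independent.
  If $X_{1},\ldots,X_{n} \in \Kcal_{K}$ satisfy $\sum_{i} \{A_{i},X_{i}\} = 0$, then all $X_{i}$ lie in $\Kcal_{F}$.
\end{lemma}
\begin{proof}
  For $v$ trivial on $F$, the tame symbol gives $\sum_{i} v(X_{i}) A_{i} = 0$, so $v(X_{i}) = 0$ for all $i$.
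  The common kernel of these valuations is a rational subspace.
  It equals $\Kcal_{F}$, because each $x \in K \smallsetminus F$ belongs to a transcendence basis of $K|F$, and the resulting $x$-adic valuation extends to $K$.
\end{proof}

\begin{lemma}\label{lemma:annihilators}
  Let $C \in \Kcal_{K}$ be nonzero.
  \begin{enumerate}
    \item If $C \in \Kcal_{k}$ for a ground field $k$, then $\Ann(C) = \Kcal_{k}$, and this subspace is isotropic.
    \item If $C$ is rational and $\Ann(C)$ is isotropic, then $C \in \Kcal_{k}$ for some ground field $k$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Assertion (1) follows from Fact~\ref{fact:torsion} and Lemma~\ref{lemma:constants}.
  In (2), we may take $C = [f]$.
  If $f$ lies in no ground field, then $K$ has characteristic zero and $f$ is transcendental.
  Both $[1-f]$ and $[1+f]$ lie in $\Ann(C)$.
  Their product is nonzero, since in $\Qbb(f)$ its tame symbol at $f = 1$ is $[2]$.
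\end{proof}

\subsection{Joining two pairs}

We say that $Z$ \emph{joins} $(X,Y)$ to $(A,B)$ if
\[ (X - A) \perp (Z - A) \quad \text{and} \quad (Y - B) \perp (Z - B). \]
For distinct $x,a \in K \smallsetminus \{0,1\}$, the Steinberg relations for $x/a$ and $(1-x)/(1-a)$ show that
\begin{equation}\label{equation:standard_join}
  [x-a] \ \text{ joins } \ ([x],[1-x]) \ \text{ to } \ ([a],[1-a]).
\end{equation}
The next lemma is our substitute for the theory of commuting pairs of~\cite{BT02} and~\cite[\S 3]{Topaz}.
It says that a pair which can be joined to $(A,B)$ behaves at $v$ like a multiple of $([x],[1-x])$.

\begin{lemma}\label{lemma:four_cases}
  Suppose that $X \perp Y$ and that $Z$ joins $(X,Y)$ to $(A,B)$.
  Let $v$ be a valuation and put $\tau = \tau_{v}$.
  Assume that $v(A) = v(B) = 0$ and that $\tau A, \tau B$ are linearly independent.
  \begin{enumerate}
    \item If $v(X) \neq 0 = v(Y)$, then $v(Z) = 0$, $\tau Y = 0$ and $\tau Z = \tau A$.
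    \item If $v(X) = 0 \neq v(Y)$, then $v(Z) = 0$, $\tau X = 0$ and $\tau Z = \tau B$.
    \item If $v(X)$ and $v(Y)$ are both nonzero, then $v(X) = v(Y) = v(Z)$ and $\tau X = \tau Y = \tau Z$.
    \item If $v(X) = v(Y) = 0 \neq v(Z)$, then $\tau X = \tau A$ and $\tau Y = \tau B$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $\xi,\eta,\omega$ be the values of $v$ on $X,Y,Z$.
  By~\eqref{equation:tame},
  \[ \xi \tau Y = \eta \tau X, \quad \xi (\tau Z - \tau A) = \omega (\tau X - \tau A), \quad \eta (\tau Z - \tau B) = \omega (\tau Y - \tau B). \]
  Subtract $\xi$ times the third equation from $\eta$ times the second, and use the first.
  This gives
  \[ \eta (\omega - \xi) \tau A + \xi (\eta - \omega) \tau B = 0, \]
  so $\eta(\omega - \xi) = \xi(\eta - \omega) = 0$.
  The assertions about $v$ follow, and the three equations then give those about $\tau$.
\end{proof}

\subsection{Vanishing symbols}

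The following is a K-theoretic analogue of the logarithmic Castelnuovo-de Franchis theorem; compare~\cite{Arapura}.

\begin{proposition}\label{proposition:one_variable}
  Let $X,Y \in \Kcal_{K}$ be linearly independent with $X \perp Y$, and let $[f_{1}],\ldots,[f_{m}]$ be a basis of their hull.
  Then $f_{1},\ldots,f_{m}$ generate a field of absolute transcendence degree at most $1$.
\end{proposition}
\begin{proof}
  Let $\Fbb \subset \bar K$ be the algebraic closure of the prime field, and let $W_{0} \subset \Pbb^{m}_{\Fbb}$ be the variety with generic point $(1:f_{1}:\cdots:f_{m})$.
  Suppose that $\dim W_{0} \geq 2$.
  By de Jong's theorem~\cite[Theorem 4.1]{deJong}, there is a generically finite surjection $W \to W_{0}$, with $W$ a smooth projective variety, such that the preimage $D$ of the coordinate hyperplanes is a strict normal crossings divisor.

  The divisor $D$ is connected.
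  Indeed, the Stein factorization of $W \to W_{0}$ is a normal projective variety of dimension at least $2$.
  The coordinate hyperplanes pull back to an ample divisor on it, and such a divisor is connected by~\cite[III.7.9]{Hartshorne}.

  Along a component $E$ of $D$, some homogeneous coordinate vanishes and some other does not.
  So $\ord_{E}$ is nonzero on the hull, and $(\ord_{E} X, \ord_{E} Y)$ is a nonzero vector in $\Lambda^{2}$.
  Suppose that $E$ meets another component $E'$.
  Near the generic point of a component $T$ of $E \cap E'$, each $f_{i}$ is a unit times a monomial in local equations of $E$ and $E'$.
  Applying~\eqref{equation:tame} to $\ord_{E}$ and taking orders along $T$, we get
  \[ \ord_{E}(X) \ord_{E'}(Y) = \ord_{E}(Y) \ord_{E'}(X). \]
  By connectedness, all the vectors $(\ord_{E} X, \ord_{E} Y)$ are proportional.

  Hence some nonzero combination $U$ of $X$ and $Y$ has trivial divisor on $W$, that is, $U \in \Kcal_{\Fbb}$.
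  Since $U \perp X$ and $U \perp Y$, Lemma~\ref{lemma:constants} gives $X,Y \in \Kcal_{\Fbb}$.
  But then all $f_{i}$ lie in $\Fbb$, a contradiction.
\end{proof}

\section{Recovering ground fields}

For $\Lambda = \Qbb$, Lemma~\ref{lemma:annihilators} already characterizes the subspaces $\Kcal_{k}$.
For larger $\Lambda$, we must exclude the possibility that an isomorphism sends $\Kcal_{k}$ to a subspace with no nonzero rational element.
We use the following theorem, which was first proved under a stronger hypothesis by Bombieri-Masser-Zannier~\cite{BMZ}.

\begin{theorem}[Maurin~\cite{Maurin}]\label{theorem:Maurin}
  An irreducible curve in $\Gm^{m}$ over $\bar\Qbb$ which is not contained in a proper algebraic subgroup meets the union of the algebraic subgroups of codimension at least $2$ in a finite set.
\end{theorem}

We will apply this in the following form.
Let $\Gamma$ be a smooth projective curve over $\bar\Qbb$, and let $R \subset \Qcal_{\bar\Qbb(\Gamma)}$ be a finite-dimensional $\Qbb$-subspace.
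Then, for all but finitely many $Q \in \Gamma$,
\begin{equation}\label{equation:Maurin}
  \ord_{Q}(R) = 0 \quad \text{and} \quad \dim_{\Qbb} (R \cap \ker \tau_{Q}) \le 1.
\end{equation}
This is clear if $R$ consists of constants.
Otherwise, map $\Gamma$ rationally to a torus by functions representing a basis of $R$, and apply the theorem to the image.

\begin{theorem}\label{theorem:ground_fields}
  Let $\phi : \Kcal_{K} \to \Kcal_{L}$ be a compatible isomorphism, and let $k$ be a ground field of $K$.
  Then $\phi(\Kcal_{k}) = \Kcal_{l}$ for some ground field $l$ of $L$.
\end{theorem}
\begin{proof}
  The subspace $\Hcal := \phi(\Kcal_{k})$ is isotropic, and it is the annihilator of each of its nonzero elements.
  By Lemma~\ref{lemma:annihilators}, it is enough to find a nonzero rational element in $\Hcal$.
  Assume that there is none.

  By Lemma~\ref{lemma:independent_powers}, there is an $a \in k$ such that $A := \phi[a]$ and $B := \phi[1-a]$ are linearly independent.
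  By Proposition~\ref{proposition:one_variable}, we have $A,B \in \Kcal_{F}$ for a finitely generated subfield $F \subset L$ of absolute transcendence degree at most $1$.
  If $\dim F \le 1$, then $F$ lies in a ground field $l$ and $\Hcal = \Ann(A) = \Kcal_{l}$, contrary to our assumption.
  So $F$ has transcendence degree $1$ over $\Qbb$.

  Call a subspace of $\Kcal_{L}$ \emph{$K$-rational} if it is spanned by elements of $\phi(\Qcal_{K})$.
  Call a valuation $v$ of $L$ \emph{admissible} if $v(A) = v(B) = 0$ and $\tau_{v} A, \tau_{v} B$ are linearly independent.

  \emph{Step 1. If $v$ is admissible, then $\Ucal_{v}^{1}$ is $K$-rational.}
  By Lemma~\ref{lemma:contraction}, this subspace is spanned by the elements $\iota_{v}(X \wedge Y)$, where $X = \phi[x]$ and $Y = \phi[1-x]$ for $x \in K \smallsetminus \{0,1\}$.
  For $x = a$, this element is zero.
  For $x \neq a$, we apply Lemma~\ref{lemma:four_cases} to the image of~\eqref{equation:standard_join}.
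  It shows that $v(X) = 0$, or $v(Y) = 0$, or $v(X) = v(Y)$.
  So $\iota_{v}(X \wedge Y)$ is a multiple of $X$, $Y$ or $X - Y$, all of which lie in $\phi(\Qcal_{K})$.

  \emph{Step 2. Let $f \in F$ be transcendental, and let $g \in L^{\times}$ satisfy $[g] \notin \Qbb[f]$.
  Then there is an admissible $v$ with $[f] \in \Ucal_{v}^{1}$ and $[g] \notin \Ucal_{v}^{1}$.}
  Inside $\bar L$, put $F' = \bar\Qbb \cdot F(g)$ if $g$ is algebraic over $F$, and $F' = \bar\Qbb \cdot F$ otherwise.
  The curve with function field $F'$ has infinitely many points $Q$ at which the value of $f$ is a root of unity.
  Choose one such that~\eqref{equation:Maurin} holds for the hull $R$ of $A,B$, and also for $\Qbb[f] + \Qbb[g]$ if $g \in F'$.

  The kernel of $\tau_{Q}$ on $\Lambda \otimes R$ is zero or a rational line, so it meets $\Hcal$ trivially.
  Hence $\tau_{Q} A$ and $\tau_{Q} B$ are linearly independent.
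  If $g \in F'$, then $\tau_{Q}[g] \neq 0$, because $\tau_{Q}[f] = 0$.
  Now extend $\ord_{Q}$ to $\bar L$ by prolonging the Gauss valuation attached to a transcendence basis of $\bar L|F'$, chosen to contain $g$ if $g \notin F'$.
  The restriction $v$ to $L$ is admissible.
  A power of $f$ is a principal unit, whereas $g$ is a unit whose residue is not a root of unity.

  \emph{Step 3. Conclusion.}
  Let $f \in F$ be transcendental, and intersect the subspaces $\Ucal_{v}^{1}$ over all admissible $v$ with $[f] \in \Ucal_{v}^{1}$.
  The intersection is rational, so it is the line spanned by $[f]$, by Step 2.
  By Step 1, this line is also $K$-rational.
  Lemma~\ref{lemma:common_scalar} now gives $\Qcal_{F} \subset \lambda \phi(\Qcal_{K})$ for some $\lambda \in \Lambda^{\times}$.
  Since $\lambda \phi(\Qcal_{K})$ is a $\Qbb$-structure on $\Kcal_{L}$, its intersection with $\Kcal_{F} = \Lambda \otimes \Qcal_{F}$ is $\Qcal_{F}$.
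  This intersection contains $\lambda A$, which is therefore a nonzero rational element of $\Hcal$.
  This contradiction proves the theorem.
\end{proof}

\section{Steinberg pairs}

In this section, $K$ is perfect with $\dim K \geq 2$, and $k$ is a ground field of $K$.
For $\lambda \in \Lambda^{\times}$, put
\[ \Pcal_{\lambda} := \{ (\lambda[x], \lambda[1-x]) \mid x \in K \smallsetminus k \}. \]
A \emph{Steinberg pair} over $k$ is an element of some $\Pcal_{\lambda}$.
We first recognize these pairs, then sort them into the sets $\Pcal_{\lambda}$, and finally recover $K$ from any one of these sets.

\subsection{Detecting Steinberg pairs}

For $X,Y \in \Kcal_{K}$, let $\Ecal(X,Y)$ be the set of linearly independent pairs $(A,B)$ in $\Kcal_{k}$ such that some $Z \in \Kcal_{K}$ joins $(X,Y)$ to $(A,B)$.

\begin{theorem}\label{theorem:steinberg}
  A pair $(X,Y)$ in $\Kcal_{K}$ is a Steinberg pair over $k$ if and only if the following hold:
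  \begin{enumerate}
    \item One has $X \perp Y$, and $X,Y$ are linearly independent modulo $\Kcal_{k}$.
    \item For some nonzero $C \in \Kcal_{k}$, the set $J$ of all $q \in \Qbb$ such that $(qC,B) \in \Ecal(X,Y)$ for some $B$ is unbounded.
  \end{enumerate}
\end{theorem}
\begin{proof}
  An element of $\Pcal_{\lambda}$ satisfies (1).
  It satisfies (2) with $C = \lambda[c]$, for any $c \in k^{\times}$ which is not a root of unity, by Lemma~\ref{lemma:independent_powers} and~\eqref{equation:standard_join} with $a = c^{n}$.
  Conversely, assume (1) and (2).
  For each $q \in J$, choose $B_{q} \in \Kcal_{k}$ independent from $qC$, and $Z_{q}$ joining $(X,Y)$ to $(qC,B_{q})$.

  \emph{Step 1. Reduction to a curve.}
  Let $[f_{1}],\ldots,[f_{m}]$ be a basis of the hull of $X,Y$.
  By Proposition~\ref{proposition:one_variable} and (1), the locus $\Gamma_{0} \subset \Gm^{m}$ of $(f_{1},\ldots,f_{m})$ over $\bar k$ is a curve.
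  It is not a coset of a subtorus, since the hull has dimension at least $2$ modulo constants.
  So its stabilizer in $\Gm^{m}(\bar k)$ is finite.
  Dividing by the stabilizer replaces the $f_{i}$ by monomials which again give a basis of the hull.
  We may thus assume that the stabilizer is trivial.

  Let $\Gamma$ and $\Sigma$ be as in Lemma~\ref{lemma:torsion_translates}, and put $F = \bar k(\Gamma) \subset \bar K$.
  The elements $X,Y,C,B_{q}$ all lie in $\Kcal_{F}$.
  Applying a retraction from Lemma~\ref{lemma:retraction} to each $Z_{q}$, we may assume that $Z_{q} \in \Kcal_{F}$ as well.
  An element of $\Kcal_{F}$ has a divisor of degree zero with coefficients in $\Lambda$, and this divisor vanishes only for the \emph{constant} elements, those in $\Kcal_{\bar k}$.

  By minimality of the hull, $\Sigma$ is the union of the supports of $\dv X$ and $\dv Y$.
  Write $\Sigma = \Sigma_{0} \sqcup \Sigma_{1} \sqcup \Sigma_{\infty}$ according to cases (1), (2), (3) of Lemma~\ref{lemma:four_cases}, and put
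  \[ D := \sum_{P \in \Sigma_{\infty}} \ord_{P}(X) \cdot P, \qquad \lambda := -\deg D. \]
  By that lemma, $\dv X - D$ is supported on $\Sigma_{0}$, $\dv Y - D$ is supported on $\Sigma_{1}$, and $\dv Z_{q} - D$ is supported outside $\Sigma$.
  Moreover,
  \begin{equation}\label{equation:values}
    \tau_{P} Z_{q} =
    \begin{cases}
      qC & \text{if } P \in \Sigma_{0}, \\
      B_{q} & \text{if } P \in \Sigma_{1}, \\
      \tau_{P} X = \tau_{P} Y & \text{if } P \in \Sigma_{\infty}.
    \end{cases}
  \end{equation}

  \emph{Step 2. For large $|q|$, the support $T_{q}$ of $\dv Z_{q} - D$ has at most one point.}
  For $Q \in T_{q}$, Lemma~\ref{lemma:four_cases}(4) gives $\tau_{Q} X = qC$ and $\tau_{Q} Y = B_{q}$.
  Write $X = \sum_{i} \mu_{i} [f_{i}]$.
  Choose a $\Qbb$-linear map $\sigma : \Lambda \to \Qbb$ such that the induced map $\Kcal_{\bar k} \to \Qcal_{\bar k}$ does not kill $C$.
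  Then
  \[ |q| \cdot \|\sigma C\| \le \sum_{i} |\sigma(\mu_{i})| \cdot h(f_{i}(Q)). \]
  Consequently,
  \begin{equation}\label{equation:escape}
    \text{a bounded subset of $\Gamma$ is disjoint from $T_{q}$ once $|q|$ is large.}
  \end{equation}
  If $Q,Q' \in T_{q}$, then $\tau_{Q} - \tau_{Q'}$ kills $X$ and $Y$, and hence their hull.
  The claim now follows from Lemma~\ref{lemma:torsion_translates}.
  We remove a bounded set from $J$ so that the claim holds for all $q \in J$.

  \emph{Step 3. The sets $\Sigma_{0},\Sigma_{1},\Sigma_{\infty}$ are nonempty, and $\lambda \neq 0$.}
  Note that $\dv Z_{q} = D$ if $\lambda = 0$, by Step 2.
  If $\Sigma_{\infty}$ is empty, then $Z_{q}$ is constant, while $\Sigma_{0}$ and $\Sigma_{1}$ are nonempty by (1).
  Then~\eqref{equation:values} gives $qC = B_{q}$, which is impossible.

  If $\Sigma_{0}$ is empty, then $\dv X = D$ and $\lambda = 0$.
  So $Z_{q} - X$ is constant, and it is zero by~\eqref{equation:values} on $\Sigma_{\infty}$.
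  It follows that
  \[ 0 = \{Y - B_{q}, X - B_{q}\} = \{B_{q}, Y - X\}, \]
  which contradicts (1) by Lemma~\ref{lemma:constants}.
  In the same way, $\Sigma_{1}$ is nonempty.

  Finally, suppose that $\lambda = 0$, and take $q \neq q'$ in $J$.
  Then $Z_{q} - Z_{q'}$ is constant, yet its value is $(q-q')C$ on $\Sigma_{0}$ and $0$ on $\Sigma_{\infty}$.
  So $\lambda \neq 0$.

  \emph{Step 4. The curve is a line.}
  We now have $T_{q} = \{Q_{q}\}$ and $\dv Z_{q} = \lambda Q_{q} + D$.
  Fix $q_{0} \in J$.
  The divisor of $Z_{q} - Z_{q_{0}}$ is $\lambda(Q_{q} - Q_{q_{0}})$, so $Q_{q} - Q_{q_{0}}$ is torsion in the Jacobian.
  By~\eqref{equation:escape} and \S\ref{subsection:heights}, the curve $\Gamma$ has genus zero.

  Suppose that one of $\Sigma_{0},\Sigma_{1},\Sigma_{\infty}$ contains distinct points $P,P'$.
  Choose a coordinate $t$ with values $0,\infty,1$ at $P,P',Q_{q_{0}}$, and put $t_{q} = t(Q_{q})$.
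  Up to a constant, $Z_{q} - Z_{q_{0}}$ equals $\lambda[(t-t_{q})/(t-1)]$.
  By~\eqref{equation:values}, it takes the same value at $P$ and $P'$.
  Thus every $t_{q}$ is a root of unity, which contradicts~\eqref{equation:escape}.

  There is therefore a coordinate $x$ on $\Gamma$ in which $\Sigma_{j} = \{j\}$ for $j = 0,1,\infty$.
  The elements $X - \lambda[x]$ and $Y - \lambda[1-x]$ are constant.
  By Lemma~\ref{lemma:four_cases}, they vanish at $x = 1$ and $x = 0$ respectively, so both are zero.
  Lemma~\ref{lemma:pair_determines}(2) gives $x \in K$, and hence $(X,Y) \in \Pcal_{\lambda}$.
\end{proof}

\subsection{Comparing scalars}

As $K$ is perfect, one has $\Pcal_{p\lambda} = \Pcal_{\lambda}$.
We show that this is the only ambiguity in $\lambda$.

\begin{proposition}\label{proposition:scalars}
  Let $(X,Y) \in \Pcal_{\lambda}$ and $(X',Y') \in \Pcal_{\mu}$.
  Then $\Ecal(X,Y) = \Ecal(X',Y')$ if and only if $\lambda/\mu \in p^{\Zbb}$.
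  In particular, $\Pcal_{\lambda}$ is the set of Steinberg pairs $(X',Y')$ with $\Ecal(X',Y') = \Ecal(X,Y)$.
\end{proposition}
\begin{proof}
  Let $\Ecal_{k}$ be the set of linearly independent pairs in $\Kcal_{k}$ of the form $([a],[1-a])$ with $a \in \bar k$.
  We claim that $\Ecal(X,Y) = \lambda \Ecal_{k}$.
  Write $(X,Y) = (\lambda[x],\lambda[1-x])$.
  For the inclusion $\supset$, apply a retraction for $k(a,x)|k(x)$ to $\lambda[x-a]$.
  Conversely, let $Z$ join $(X,Y)$ to $(A,B) \in \Ecal(X,Y)$.
  After a retraction, we may assume that $Z \in \Kcal_{\bar k(x)}$.
  By Lemma~\ref{lemma:four_cases}, its orders at $0,1,\infty$ are $0,0,-\lambda$.
  So it has nonzero order at some other point $a \in \bar k$, and the same lemma gives $(A,B) = (\lambda[a],\lambda[1-a])$.

  The Frobenius of $\bar k$ shows that $p\Ecal_{k} = \Ecal_{k}$.
  It remains to prove that $\rho \Ecal_{k} = \Ecal_{k}$ implies $\rho \in p^{\Zbb}$.
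  The set $\Ecal_{k}$ is nonempty by Lemma~\ref{lemma:independent_powers}, so $\rho \in \Qbb^{\times}$.

  In characteristic zero, we have $([3],[2]) \in \Ecal_{k}$.
  Hence some $b \in \bar\Qbb \subset \Cbb$ satisfies $|b| = 3^{\rho}$ and $|1-b| = 2^{\rho}$.
  The inequalities $3^{\rho} - 2^{\rho} \le 1 \le 3^{\rho} + 2^{\rho}$ force $-1 < \rho \le 1$.
  The same holds for $\rho^{-1}$, so $\rho = 1$.

  In positive characteristic, there are $a,b \in \bar k$, transcendental over $\Fbb_{p}$, with $[b] = \rho[a]$ and $[1-b] = \rho[1-a]$.
  By Lemma~\ref{lemma:pair_determines}(2), the fields $\Fbb_{p}(a)$ and $\Fbb_{p}(b)$ have the same perfect closure.
  Replacing $(b,\rho)$ by $(b^{p^{e}},p^{e}\rho)$ for a suitable $e \in \Zbb$, we may assume that $b \in \Fbb_{p}(a) \smallsetminus \Fbb_{p}(a^{p})$.
  Then $\Fbb_{p}(a)|\Fbb_{p}(b)$ is both separable and purely inseparable.
  So $b$ has degree one as a function of $a$, and $\rho = \pm 1$.
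  Since $b$ and $1-b$ have the same pole, $\rho = 1$.
\end{proof}

\subsection{The field operations}

Fix $\lambda$, and identify $\Pcal := \Pcal_{\lambda}$ with $K \smallsetminus k$ by Lemma~\ref{lemma:pair_determines}(1).
The map $\Pcal^{2} \to K^{\times}$ given by $(x,y) \mapsto x/y$ is surjective.

\begin{proposition}\label{proposition:operations}
  The equivalence relation $x/y = x'/y'$ on $\Pcal^{2}$, and the relations $zz' = z''$ and $z - z' = z''$ on the quotient $K^{\times}$, are first-order definable in $(\Kcal_{K},+,\Pcal)$.
  So is the map $z \mapsto \lambda[z]$.
  The formulas do not depend on $K$, $k$, $\Lambda$ or $\lambda$.
\end{proposition}
\begin{proof}
  We will use repeatedly that $K$ is not a finite union of finite-dimensional $k$-subspaces.
  Given $x,y \in \Pcal$, call $u \in \Pcal$ a \emph{solution} if there is a $w \in \Pcal$ with
  \[ [u] = [x] - [y], \quad [w] = [1-x] - [1-y], \quad [y] + [1-u] = [1-y] + [1-w]. \]
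  After multiplication by $\lambda$, these are additive relations among the coordinates of the four pairs.
  If a solution exists, then $x/y$ and $(1-x)/(1-y)$ lie outside $k$, and $x/y$ is a solution.
  Let $\Delta(x,y,u)$ state that $u$ is the only solution.
  Thus $\Delta(x,y,u)$ implies $u = x/y$.

  We claim that $\Delta(x,y,x/y)$ holds whenever $1,x,y$ are linearly independent over $k$.
  In this case $x/y$ is a solution.
  Any solution satisfies $u = \zeta x/y$, $w = \zeta'(1-x)/(1-y)$ and
  \[ y - \zeta x = \zeta'' \bigl( (1-y) - \zeta'(1-x) \bigr) \]
  for roots of unity $\zeta,\zeta',\zeta'' \in k$.
  Comparing coefficients gives $\zeta' = 1$, $\zeta'' = -1$ and $\zeta = 1$.

  Now $x/y = x'/y'$ holds if and only if there are $w,w',u,u' \in \Pcal$ with
  \[ \Delta(x,w,u), \quad \Delta(x',w',u), \quad \Delta(y,w,u'), \quad \Delta(y',w',u'). \]
  Sufficiency is immediate.
  For necessity, put $w' = wx'/x$ and choose $w$ outside four suitable two-dimensional $k$-subspaces, so that the claim applies four times.
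  Next, $zz' = z''$ holds if and only if $z = x/y$, $z' = y/w$ and $z'' = x/w$ for some $x,y,w \in \Pcal$.
  Also $\lambda[x/y]$ is the difference of the first coordinates of the pairs $x$ and $y$.

  The inclusion $\Pcal \subset K^{\times}$ is definable, since it sends $u$ to the class of any $(x,y)$ with $\Delta(x,y,u)$.
  Such a pair is given by $(uy,y)$ with $y^{-1} \notin k + ku$.
  Exchanging coordinates defines $u \mapsto 1-u$ on $\Pcal$.
  So $z - z' = z(1 - z'/z)$ is definable when $z'/z \notin k$.
  For arbitrary distinct $z,z' \in K^{\times}$, use
  \[ z - z' = (z-w) - (z'-w), \]
  where $w$ is any element for which the three differences on the right are of this kind.
  Every $w \notin kz + kz'$ has this property.
\end{proof}

\section{Main results}\label{section:main}

\subsection{Coefficients in a field}

An isomorphism $\Phi : K^{i} \to L^{i}$ induces a compatible isomorphism $\Kcal_{K} \to \Kcal_{L}$, which we denote by $\Phi_{*}$.

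\begin{theorem}\label{theorem:field_coefficients}
  Let $\Lambda$ be a field of characteristic zero, let $K$ and $L$ be fields with $\dim K \geq 2$, and let
  \[ \phi_{*} : \Lambda \otimes \KM_{*}(K) \xrightarrow{\cong} \Lambda \otimes \KM_{*}(L) \]
  be an isomorphism of graded $\Lambda$-algebras.
  Then there are a scalar $\lambda \in \Lambda^{\times}$ and an isomorphism of fields $\Phi : K^{i} \to L^{i}$ such that $\phi_{1} = \lambda \cdot \Phi_{*}$.
  The isomorphism $\Phi$ is unique up to a power of the Frobenius $x \mapsto x^{p}$.
\end{theorem}
\begin{proof}
  We may assume that $K$ and $L$ are perfect.
  Choose a ground field $k$ of $K$.
  By Theorem~\ref{theorem:ground_fields}, we have $\phi_{1}(\Kcal_{k}) = \Kcal_{l}$ for a ground field $l$ of $L$.
  As $\Kcal_{k} \neq \Kcal_{K}$, we get $l \neq L$, so $\dim L \geq 2$.

  By Theorem~\ref{theorem:steinberg}, $\phi_{1}$ maps the Steinberg pairs over $k$ onto those over $l$.
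  By Proposition~\ref{proposition:scalars}, it maps the set $\Pcal_{1}$ of $K$ onto a set $\Pcal_{\lambda}$ of $L$.
  Proposition~\ref{proposition:operations} then gives an isomorphism of fields $\Phi : K \to L$ with $\phi_{1}[z] = \lambda[\Phi(z)]$ for all $z \in K^{\times}$.

  For uniqueness, let $\Psi$ be an automorphism of $K$ such that $\Psi_{*}$ is a scalar $\rho$.
  Then $\Psi(k) = k$ and $\Pcal_{1} = \Pcal_{\rho}$, so $\rho = p^{e}$ by Proposition~\ref{proposition:scalars}.
  By Lemma~\ref{lemma:pair_determines}(1), we have $\Psi(x) = x^{p^{e}}$ for all $x \in K \smallsetminus k$, and these elements generate $K$.
\end{proof}

\subsection{Coefficients in a ring}

\begin{theorem}\label{theorem:ring_coefficients}
  Let $\Lambda$ be a commutative ring of characteristic zero, and let $K$ and $L$ be fields with $\dim K \geq 2$.
  \begin{enumerate}
    \item If $\Lambda \otimes \KM_{*}(K) \cong \Lambda \otimes \KM_{*}(L)$ as $\Lambda$-algebras, graded or not, then $K^{i} \cong L^{i}$.
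    \item If moreover the isomorphism is graded, $\Lambda$ is a domain, and the characteristic of $K$ is not a unit in $\Lambda$, then $K \cong L$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  For (1), extend scalars to a residue field of $\Qbb \otimes \Lambda$.
  Over a field, the ideal generated by degree one is the nilradical, and the graded algebra attached to its powers is the original algebra.
  We thus obtain a graded isomorphism, and Theorem~\ref{theorem:field_coefficients} applies.

  For (2), we may assume that $p > 1$ and, by symmetry, that $K$ is imperfect.
  Let $\Ocal$ be the localization of $\Lambda$ at a prime containing $p$, and let $\Lambda_{0}$ be its fraction field.
  Apply Theorem~\ref{theorem:field_coefficients} over $\Lambda_{0}$, and identify $K^{i}$ with $L^{i}$ by $\Phi$.
  Let $M$ and $N$ be the $\Zbb_{(p)}$-submodules of $\Qcal_{K^{i}}$ generated by $K^{\times}$ and $L^{\times}$, so that $\lambda \Ocal M = \Ocal N$.
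  An element $z \in (K^{i})^{\times}$ lies in $K$ if and only if $[z] \in M$, since the latter means that a prime-to-$p$ power of $z$ lies in $K$.
  The same holds for $L$ and $N$.

  Choose $x \in K \smallsetminus K^{p}$ and put $X = [x]$.
  Then $M \cap \Qbb X = \Zbb_{(p)} X$, while $N \cap \Qbb X = I X$, where $I$ is $\Qbb$ or some $p^{e}\Zbb_{(p)}$.
  The quotients of $M$ and $N$ by these submodules are torsion-free, hence flat.
  Intersecting $\lambda \Ocal M = \Ocal N$ with $\Lambda_{0} X$ therefore gives $\lambda \Ocal = I \Ocal$.
  As $p$ is not a unit in $\Ocal$, this excludes $I = \Qbb$, and so $p^{e} \Ocal M = \Ocal N$.
  Since $\Ocal$ is faithfully flat over $\Zbb_{(p)}$, we get $p^{e} M = N$.
  Hence $L = K^{p^{e}} \cong K$.
\end{proof}

\subsection{First-order reconstruction}

From now on, $\Lambda = \Qbb$.
We consider the first-order structure
\[ \Mcal(K) := (\Qbb \otimes K^{\times}, +, \perp), \]
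whose language has no sort or symbols for the scalars.

\begin{theorem}\label{theorem:interpretation}
  There are a formula $\beta(C,X,Y)$ and an interpretation with parameters $C,X,Y$, both independent of the field $K$, with the following properties.
  \begin{enumerate}
    \item The formula $\beta$ has a solution in $\Mcal(K)$ if and only if $\dim K \geq 2$.
    \item For every solution, the interpretation yields the field $K^{i}$, the field $\Qbb$ with its action on $\Kcal_{K}$, and a map $(K^{i})^{\times} \to \Kcal_{K}$ of the form $z \mapsto \lambda[z]$ with $\lambda \in \Qbb^{\times}$.
  \end{enumerate}
  In particular, if $\dim K \geq 2$ and $\Mcal(K)$ is elementarily equivalent to $\Mcal(L)$, then $K^{i}$ is elementarily equivalent to $L^{i}$.
\end{theorem}
\begin{proof}
  We may assume that $K$ is perfect.
  The first clause of $\beta$ says that $\Ann(C)$ is isotropic and different from $\Kcal_{K}$.
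  Every element is now rational, so by Lemma~\ref{lemma:annihilators} this means that $C$ is a nonzero element of $\Kcal_{k}$ for a ground field $k \neq K$.
  Such a $C$ exists exactly when $\dim K \geq 2$, and then $\Kcal_{k} = \Ann(C)$ is definable.

  To define the scalars, let $U \in \Kcal_{K} \smallsetminus \Kcal_{k}$, $U' \in \Kcal_{K}$ and $C' \in \Kcal_{k}$.
  We claim that
  \[ U \perp U' \quad \text{and} \quad (U + C) \perp (U' + C') \]
  hold if and only if $(C',U') = (qC,qU)$ for some $q \in \Qbb$.
  One direction is clear.
  For the other, the two relations give $\{C,U'\} = \{C',U\}$.
  By Lemma~\ref{lemma:constants}, the elements $C,C'$ are dependent, say $C' = qC$.
  Then $U' - qU$ lies in $\Ann(C) = \Kcal_{k}$ and annihilates $U$, so it is zero by Lemma~\ref{lemma:annihilators}.

  The claim defines the set $\Qbb C$, which we identify with $\Qbb$, together with its action on $\Kcal_{K} \smallsetminus \Kcal_{k}$.
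  The action extends to $\Kcal_{K}$ by additivity, and in particular it defines multiplication on $\Qbb$.
  The order on $\Qbb$ is definable by sums of four squares.

  Linear independence, the sets $\Ecal(X,Y)$, and both conditions of Theorem~\ref{theorem:steinberg} are now first-order.
  The second clause of $\beta$ says that $(X,Y)$ satisfies these conditions.
  Proposition~\ref{proposition:scalars} defines the set $\Pcal_{\lambda}$ containing $(X,Y)$, and Proposition~\ref{proposition:operations} gives the field after adjoining a zero.
  For the last assertion, note that $K^{i}$ satisfies a given sentence if and only if its translation holds for some solution of $\beta$.
\end{proof}

\subsection{A single sentence}

No infinite field is characterized among all fields by its own first-order theory.
The structure $\Mcal(K)$ can do better, because it always interprets the standard integers when $\dim K \geq 2$.

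\begin{theorem}\label{theorem:single_sentence}
  Let $K$ be a finitely generated field of characteristic zero which is not a number field.
  Then there is a sentence $\theta$ such that, for every field $L$, the structure $\Mcal(L)$ satisfies $\theta$ if and only if $L \cong K$.
\end{theorem}
\begin{proof}
  Fix a bijection $j \mapsto z_{j}$ from $\Nbb$ to $K$ under which addition and multiplication correspond to computable operations $\oplus$ and $\odot$ on $\Nbb$.
  By Dittmann-Pop~\cite[Theorem 1.2]{DP}, every finitely generated field of characteristic zero is bi-interpretable with the ring $\Zbb$.
  Hence every computable relation on $K$ is definable with parameters; see~\cite[\S 2]{AKNS}.
  Let $\epsilon(u,z,\mathbf{a})$ be a ring formula, with parameters $\mathbf{a}$, which defines the set of pairs $(2^{j},z_{j})$.

  By J.~Robinson's theorem~\cite{Robinson}, $\Nbb$ is definable in the field $\Qbb$.
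  Theorem~\ref{theorem:interpretation} therefore provides a sentence $\theta$ asserting the following.
  There are a solution of $\beta$, whose field has $2 \neq 0$, and a tuple $\mathbf{b}$ in this field, such that the relation
  \[ \exists u \neq 0 \ \bigl( \epsilon(u,z,\mathbf{b}) \ \text{ and } \ \lambda[u] = j \cdot \lambda[2] \bigr) \]
  between $j$ and $z$ is the graph of an isomorphism from $(\Nbb,\oplus,\odot)$ onto the field.

  The structure $\Mcal(K)$ satisfies $\theta$, with $\mathbf{b} = \mathbf{a}$.
  If $\Mcal(L)$ satisfies $\theta$, then $L^{i} \cong K$.
  In that case $L$ has characteristic zero, so $L = L^{i}$.
\end{proof}

\end{document}
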